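\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\lam}{\bar\lambda}

\begin{document}

\begin{center}
\large \bf Birational superrigidity of Fano hypersurfaces\\
with singularities of arbitrary type
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.3cm}

\begin{quote}
{\small A hypersurface of degree $N$ in ${\mathbb P}^N$ with a singular locus of dimension $\sigma$ is shown to be birationally superrigid and K-stable if its multiplicities do not exceed $N/(5(\sigma+3))$. Nothing is assumed about the tangent cones, and the bound is optimal up to a constant factor. A second criterion, in terms of log canonical thresholds of maximal ideals, is obtained for hypersurfaces and complete intersections.

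Bibliography: 22 titles.}
\end{quote}\vspace{0.3cm}

{\bf 1. Statement of the results.} Let $X\subset{\mathbb P}^{M+r}$ be a singular complex complete intersection of dimension $M$, given by equations of degrees $d_1,\dots,d_r\geqslant 2$ with $d_1+\dots+d_r=M+r$. Thus $-K_X$ is the hyperplane class $H$. Set
$$
\sigma=\dim\Sing X,\qquad k=\sigma+2r+1.
$$
For a hypersurface we write $N=M+1$ for its degree; in that case $k=\sigma+3$.

For a point $o\in X$ let $c(o)$ be the log canonical threshold of its maximal ideal, that is, the largest $t$ such that $(X,\fm_o^t)$ is log canonical at $o$. We put $c(o)=0$ unless $X$ is normal and log canonical at $o$. One always has $c(o)\leqslant M$.\vspace{0.1cm}

{\bf Theorem 1.} {\it Let $X\subset{\mathbb P}^N$ be a hypersurface of degree $N$ with a singular locus of dimension $\sigma\geqslant 0$. Suppose that each singular point $o\in X$ satisfies at least one of the two conditions
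$$
{\rm (a)}\quad \mult_oX\leqslant\frac{N}{5(\sigma+3)},\qquad\qquad
{\rm (b)}\quad c(o)\geqslant 25(\sigma+3).
$$
Then $X$ is a factorial terminal Fano variety of Picard number one, and it is birationally superrigid and K-stable.}\vspace{0.1cm}

{\bf Theorem 2.} {\it The same conclusion holds for a complete intersection $X$ of any codimension $r$, provided that at each singular point
$$
c(o)\geqslant 25(\sigma+2r+1)+4\lceil\log\deg X\rceil,
$$
where $\log$ is the natural logarithm.}\vspace{0.1cm}

{\bf Remark 1.} (i) Superrigidity means that every birational map from $X$ to a Mori fibre space is an isomorphism. In particular, $X$ is non-rational and $\operatorname{Bir}X=\operatorname{Aut}X$.\vspace{0.1cm}

(ii) Theorem 1 applies to {\it every} hypersurface of degree $N$ in ${\mathbb P}^N$ with isolated singularities of multiplicity at most $N/15$. It also applies to every hypersurface with only double points and $\sigma\leqslant N/10-3$. The tangent cones may be reducible or non-reduced, as for
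$$
x_0^{N-2}x_1^2+x_1^N+\dots+x_N^N=0,\qquad N\geqslant 30.
$$
Both (a) and (b) are within a constant factor of the best possible conditions for isolated singularities, and this is true of (a) for every $\sigma$; see Remark 2.\vspace{0.1cm}

(iii) Superrigidity of non-singular hypersurfaces of index one goes back to \cite{IM} and was established in all dimensions in \cite{dF13}. For singular ones it is expected when the singularities are mild, and the problem is to say what ``mild'' means. The results obtained so far restrict the type of the singularities. General hypersurfaces with ordinary multiple points were treated in \cite{P02a}, and the local inequality of \cite{P17} also needs a non-singular projectivized tangent cone. The bound of de Fernex \cite{dF17}, extended to complete intersections by Suzuki \cite{Su}, involves the Jacobian ideals of linear sections of $X$, and these are not controlled by the multiplicity.

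The closest work is that of Liu and Zhuang \cite{LZ}. They reduce the problem to a local estimate of colengths and prove that estimate in two situations. In the first, the tangent cones are Fano complete intersections of large index with a small singular locus. In the second, $X$ is a hypersurface whose tangent cone at a point of multiplicity $m$ is non-singular in codimension $m-1$; this allows $m$ to be at most of order $N/\log N$. Theorems 1 and 2 put no condition on the tangent cones. For good tangent cones the earlier results can be sharper than ours; for ordinary singularities see \cite{Z2,dF21}.\vspace{0.3cm}


{\bf 2. The weights of a valuation.} Let $Y\subset{\mathbb C}^{n+r}$ be an irreducible normal complete intersection of dimension $n\geqslant 2$ containing the origin $o$, and let $K={\mathbb C}(Y)$. Let $E$ be a prime divisor with centre $o$ on a non-singular birational model $W$ of $Y$. Write $v=\ord_E$, let $R\subset K$ be its valuation ring, $t$ a uniformizer, and $A$ the log discrepancy of $E$ with respect to $Y$.

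The stalk $\Omega$ of $\Omega^1_W(\log E)$ at the generic point of $E$ is a free $R$-module of rank $n$. For a rational $j$-form $\omega$, let $v(\omega)$ be the largest $e$ such that $\omega\in t^e\bigwedge^j\Omega$. For a derivation $\delta$ of $K$, let $v(\delta)$ be the largest $e$ such that $\delta(\Omega)\subset t^eR$. Since $dg\in g\Omega$ for all $g\in K$, we have
\begin{equation}\label{der}
v(\delta g)\geqslant v(\delta)+v(g).
\end{equation}
If $v(g)\neq 0$, then $dg/g$ has a non-zero residue along $E$, so $v(dg)=v(g)$. If $\omega$ generates the canonical sheaf of $Y$ at $o$, then $v(\omega)=A$.\vspace{0.1cm}

{\bf Definition 1.} Let $\Omega_0\subset\Omega$ be the $R$-submodule generated by the differentials of the linear forms on ${\mathbb C}^{n+r}$, and let $t^{\lambda_1},\dots,t^{\lambda_n}$ be its elementary divisors, $\lambda_1\leqslant\dots\leqslant\lambda_n$. We call the $\lambda_j$ the {\it weights} of $v$, and set
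$$
\Lambda_j=\lambda_1+\dots+\lambda_j,\qquad \lam=\frac{\Lambda_{n-1}}{n-1}.
$$

Thus $\Lambda_j$ is the minimum of $v(dz_1\wedge\dots\wedge dz_j)$ over all linear forms $z_1,\dots,z_j$, and general linear forms attain it. In particular, $\lambda_1=v(\fm_o)>0$. The number $\Lambda_n$ is the Mather log discrepancy, which was brought into the study of singular hypersurfaces in \cite{dF17}.

Let $\theta$ be the value of $v$ on the Jacobian ideal of $Y$, which is generated by the $r\times r$ minors of the Jacobian matrix. The wedge product of $n$ coordinate differentials is, up to sign, the complementary minor times a generator of the canonical sheaf. Hence
\begin{equation}\label{mather}
A=\Lambda_n-\theta.
\end{equation}

Fix general linear forms $z_1,\dots,z_n$. Then $dz_1,\dots,dz_n$ is a basis of $\Omega_0$, and the $z_j$ form a transcendence basis of $K$. Order the monomials $z^\alpha$ lexicographically, comparing first the exponents of $z_n$, then those of $z_{n-1}$, and so on. Write $\alpha\cdot\lambda=\sum\alpha_j\lambda_j$.\vspace{0.1cm}

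{\bf Proposition 1.} {\it If $z^\alpha$ is the highest monomial of a non-zero polynomial $g\in{\mathbb C}[z_1,\dots,z_n]$, then $v(g)\leqslant\alpha\cdot\lambda$.}\vspace{0.1cm}

{\bf Proof.} Choose a basis $e_1,\dots,e_n$ of $\Omega$ such that, for each $j$, the forms $e_1,\dots,e_j$ span the same $K$-space as $dz_1,\dots,dz_j$. Then $dz_j=\sum_{i\leqslant j}c_{ji}e_i$, where $v(c_{jj})=\Lambda_j-\Lambda_{j-1}=\lambda_j$. Let $e_j^*$ be the dual basis. The derivation $\delta_j=c_{jj}^{-1}e_j^*$ has $v(\delta_j)=-\lambda_j$ and acts on ${\mathbb C}[z_1,\dots,z_j]$ as $\partial/\partial z_j$. Therefore $\delta_1^{\alpha_1}\cdots\delta_n^{\alpha_n}g$ is a non-zero constant, and (\ref{der}) gives $0\geqslant v(g)-\alpha\cdot\lambda$. Q.E.D.\vspace{0.3cm}


{\bf 3. Start of the proof.} Suppose that $X$ carries a maximal singularity. Following Zhuang \cite{Z1} and Liu and Zhuang \cite{LZ}, we pass to a linear section $Y$ with at most one singular point and apply Nadel vanishing. In Section 4 this produces a valuation on $Y$ whose log discrepancy is small compared with its mean weight $\lam$.

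The new ingredient is in Section 5. It is a lower bound for the Milnor number of a hypersurface singularity in terms of the weights of any divisorial valuation. The Milnor number is also bounded from above by Bezout's theorem. In Section 6 we check that, under our hypotheses, the two bounds are incompatible.

Under the hypotheses of either theorem, $M\geqslant 10k-1$: condition (a) at a singular point gives $N\geqslant 10k$, and the other conditions give $M\geqslant c(o)\geqslant 25k$. In particular, $X$ is non-singular in codimension 3. By Grothendieck's theorem \cite[XI, 3.14]{SGA}, applied to the affine cone, $X$ is factorial and $\operatorname{Cl}X={\mathbb Z}H$.\vspace{0.1cm}

{\bf Proposition 2.} {\it Let $Z$ be an effective cycle on $X$ of codimension $j\in\{1,2\}$ and class $dH^j$. Outside a closed subset of dimension at most $\sigma+jr$, the variety $X$ is non-singular and $\mult_xZ\leqslant d$.}\vspace{0.1cm}

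{\bf Proof.} On a non-singular complete intersection of codimension $r$, in a projective space of dimension at least $3(r+1)$, such a cycle has multiplicity at most $d$ along every subvariety of dimension $jr$. This is \cite[Proposition 5]{P02b} for $r=1$ and \cite[Proposition 2.1]{Su} in general; see also \cite[Proposition 2]{P17}. Apply it to the section of $X$ by $\sigma+1$ general hyperplanes, which is non-singular. Q.E.D.\vspace{0.1cm}

Both theorems will be deduced from the next statement.\vspace{0.1cm}

{\bf Proposition 3.} {\it Let $X$ be as in Theorem 1 or Theorem 2. Let $\Delta\sim_{\mathbb Q}\gamma H$ be an effective ${\mathbb Q}$-divisor with $\gamma\leqslant 1$. If $(X,2\Delta)$ is log canonical outside a closed subset of dimension at most $k-1$, then $(X,\Delta)$ is canonical.}\vspace{0.1cm}

{\bf Deduction of Theorems 1 and 2.} Let $\Sigma\subset|dH|$ be a mobile linear system. Take $D_1,D_2\in\Sigma$ without common components, and let $\mathfrak a$ be the ideal generated by their equations. By Proposition 2, outside a closed set $B$ of dimension at most $\sigma+2r=k-1$, the variety $X$ is non-singular and $\mult_x(D_1\circ D_2)\leqslant d^2$.

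For $x\notin B$, the restriction of $\mathfrak a$ to a general surface through $x$ has multiplicity at most $d^2$. Its log canonical threshold is therefore at least $2/d$, by \cite[Theorem 0.1]{dFEM}. By inversion of adjunction, $(X,\mathfrak a^{2/d})$ is log canonical outside $B$. Replace $D_1,D_2$ by two general members of the pencil they span. Then $\Delta=\frac{1}{2d}(D_1+D_2)$ satisfies the hypotheses of Proposition 3. Hence $(X,\Delta)$ is canonical, and so is $(X,\frac1d\Sigma)$.

The centre of any exceptional divisor lies in the base locus of some mobile system, so $X$ is terminal. By the Noether--Fano criterion \cite[Theorem 1.26]{CS}, $X$ is birationally superrigid.

Now let $D\sim_{\mathbb Q}H$ be effective. At a non-singular point where $\mult_xD\leqslant 1$, the pair $(X,D)$ is canonical \cite[3.14.1]{Ko}. By Proposition 2 we may thus apply Proposition 3 to $\Delta=\frac12D$. The pair $(X,\frac12D)$ is canonical, and its coefficients are at most $\frac12$, so it is klt. A birationally superrigid Fano variety on which every effective $D\sim_{\mathbb Q}-K_X$ has log canonical threshold greater than $\frac12$ is K-stable, by \cite[Theorem 1.2]{SZ} in the form quoted in \cite{Z1,LZ}. Q.E.D.\vspace{0.1cm}

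It remains to prove Proposition 3. Assume that some exceptional divisor $F$ has log discrepancy less than 1 with respect to $(X,\Delta)$. By Proposition 2 and \cite[3.14.1]{Ko}, its centre $C$ has dimension at most $\sigma+r\leqslant k-2$. Let $o$ be a general point of $C$. On a log resolution, blow up a component of the fibre of $F\to C$ over $o$. This gives a divisor with centre $o$ whose log discrepancy with respect to $(X,\Delta)$ is less than $1+\dim C\leqslant k-1$.

Hence, for general hyperplane sections $H_1,\dots,H_{k-1}$ through $o$, the pair $(X,\Delta+\sum H_i)$ is not log canonical at $o$. Set
$$
Y=H_1\cap\dots\cap H_{k-1}\subset{\mathbb P}^{n+r},\qquad n=\dim Y=M-k+1\geqslant 9k,
$$
and keep the symbol $\Delta$ for its restriction to $Y$. We have $K_Y=(k-2)H$, and the following properties hold.
\begin{itemize}
\item[(Y1)] $Y$ is non-singular outside $o$, and $(Y,2\Delta)$ is log canonical outside a finite set.
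\item[(Y2)] $(Y,\Delta)$ is not log canonical at $o$.
\item[(Y3)] If $c(o)\geqslant k$, then $(Y,\fm_o^{c(o)-k+1})$ is log canonical at $o$.
\end{itemize}
Property (Y1) follows from Bertini's theorem. Property (Y2) follows from inversion of adjunction for log canonicity \cite{Ka}, applied to one hyperplane at a time; all the intermediate sections are normal. Property (Y3) follows by adjunction from the log canonicity of $(X,\sum H_i+\fm_o^{c(o)-k+1})$.

From now on all valuations are divisorial valuations on $Y$ with centre $o$. We use the notation of Section 2 in an affine chart with origin $o$.\vspace{0.3cm}


{\bf 4. A valuation of small discrepancy.} We first bound the order of $\Delta$ along an arbitrary valuation.\vspace{0.1cm}

{\bf Proposition 4.} {\it Every valuation $v$ satisfies $2v(\Delta)-A\leqslant 2k\lam$.}\vspace{0.1cm}

{\bf Proof.} Otherwise $(2-\eta)v(\Delta)-A>2k\lam$ for a small rational $\eta>0$. Let ${\cal J}$ be the multiplier ideal of $(Y,(2-\eta)\Delta)$. Every $g\in{\cal J}_o$ satisfies
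$$
v(g)>(2-\eta)v(\Delta)-A>2k\lam.
$$
By (Y1), ${\cal J}$ defines a finite subscheme. The class $kH-K_Y-(2-\eta)\Delta$ is ample, so $H^1(Y,{\cal J}(k))=0$ by Nadel vanishing \cite[Theorem 9.4.17]{La}. Since $r\leqslant k-1$, we get
\begin{equation}\label{upper}
\dim{\cal O}_{Y,o}/{\cal J}_o\leqslant h^0({\cal O}_Y(k))\leqslant\binom{n+r+k}{k}\leqslant\binom{n+2k-1}{k}.
\end{equation}

By Proposition 1, the monomials $z^\alpha$ with $\alpha\cdot\lambda\leqslant 2k\lam$ are linearly independent modulo ${\cal J}_o$. Take a monomial of degree at most $2k$ in $z_1,\dots,z_{n-1}$ and permute these variables cyclically. The average of $\alpha\cdot\lambda$ over the $n-1$ shifts is at most $2k\lam$. So every orbit of the cyclic group contains one of the independent monomials, and
\begin{equation}\label{lower}
\dim{\cal O}_{Y,o}/{\cal J}_o\geqslant\frac{1}{n-1}\binom{n+2k-1}{2k}.
\end{equation}
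However, $n\geqslant 9k$ and $k\geqslant 3$ imply
$$
\binom{n+2k-1}{2k}\Big/\binom{n+2k-1}{k}=\prod_{i=1}^k\frac{n-1+i}{k+i}\geqslant\frac{n}{k+1}\,4^{k-1}>n.
$$
Thus (\ref{upper}) and (\ref{lower}) contradict each other. Q.E.D.\vspace{0.1cm}

The next proof uses a device from \cite[Section 3]{P17}: inversion of adjunction on a general linear section yields a singularity whose centre on the blow up of $o$ has large dimension. For us this means that many weights are equal to the smallest one.\vspace{0.1cm}

{\bf Proposition 5.} {\it For every integer $s$ with $0\leqslant s\leqslant n-2$ there is a valuation $v$ such that}
$$
\lambda_1=\dots=\lambda_{s+1}\qquad\mbox{\it and}\qquad A<2k\lam+2s\lambda_1.
$$

{\bf Proof.} Let $\pi\colon W\to Y$ be a log resolution of $Y$, $\Delta$ and $\fm_o$. The projection from $o$ lifts to a morphism $\psi\colon W\to{\mathbb P}^{n+r-1}$. Let $Y_s$ be the section of $Y$ by $s$ general hyperplanes through $o$. Its strict transform $W_s$ is the preimage under $\psi$ of a general linear subspace of codimension $s$, so $W_s$ is a log resolution of $(Y_s,\Delta|_{Y_s})$. By adjunction,
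$$
\pi^*(K_{Y_s}+\Delta|_{Y_s})=K_{W_s}+\sum_E\bigl(1-A(E)+\ord_E\Delta+s\ord_E\fm_o\bigr)E|_{W_s},
$$
where $E$ runs over the exceptional divisors and the strict transforms of the components of $\Delta$.

By (Y2) and \cite{Ka}, the pair $(Y_s,\Delta|_{Y_s})$ is not log canonical at $o$. Therefore some $E$ with coefficient greater than 1 meets $W_s$ over $o$. If $\pi(E)$ had positive dimension, we would have $\ord_E\fm_o=0$, and $(Y,\Delta)$ would fail to be log canonical along $\pi(E)$, contrary to (Y1). So $v=\ord_E$ has centre $o$, and
$$
A<v(\Delta)+s\lambda_1.
$$
Together with Proposition 4 this gives the required inequality.

Since $E$ meets $W_s$, we have $\dim\psi(E)\geqslant s$. For general linear forms, the restrictions of $z_2/z_1,\dots,z_{s+1}/z_1$ to $E$ are therefore algebraically independent. Now
$$
dz_1\wedge\dots\wedge dz_{s+1}=z_1^{s+1}\,\frac{dz_1}{z_1}\wedge d\Bigl(\frac{z_2}{z_1}\Bigr)\wedge\dots\wedge d\Bigl(\frac{z_{s+1}}{z_1}\Bigr),
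$$
and the form that multiplies $z_1^{s+1}$ has a non-zero residue along $E$. Thus $\Lambda_{s+1}=(s+1)\lambda_1$, and the first $s+1$ weights are equal. Q.E.D.\vspace{0.3cm}


{\bf 5. The local inequalities.} In this section $o$ is a singular point of $Y$. We will use the following elementary fact: for $\rho_1,\dots,\rho_d,\tau>0$, the number of $\alpha\in{\mathbb Z}_{\geqslant 0}^d$ with $\sum\alpha_i\rho_i<\tau$ is at least the volume $\tau^d/(d!\,\rho_1\cdots\rho_d)$ of the corresponding simplex.

The first inequality holds for any $r$. It is a variant of the volume estimates of \cite{dFEM,dFM}.\vspace{0.1cm}

{\bf Proposition 6.} {\it Every valuation satisfies $\theta^n\leqslant\deg X\cdot M^n\lambda_1\cdots\lambda_n$.}\vspace{0.1cm}

{\bf Proof.} The Jacobian ideal is $\fm_o$-primary, and it is generated by polynomials of degree at most $\sum(d_i-1)=M$. Let $\mathfrak q\subset{\cal O}_{Y,o}$ be generated by $n$ general linear combinations of them. By Bezout's theorem \cite[12.3]{Fu}, its colength $e$ is at most $\deg X\cdot M^n$. As $Y$ is Cohen--Macaulay, $\mathfrak q^p$ has colength $e\binom{p+n-1}{n}$. By Proposition 1, the monomials with $\alpha\cdot\lambda<p\theta$ are linearly independent modulo $\mathfrak q^p$. Letting $p\to\infty$, we get $e\geqslant\theta^n/(\lambda_1\cdots\lambda_n)$. Q.E.D.\vspace{0.1cm}

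This estimate does not involve the multiplicity of $o$. For hypersurfaces we now prove one that does. It is an analogue, for arbitrary divisorial valuations, of the Milnor--Orlik formula \cite{MO} and of the resulting lower bound for monomial valuations (see \cite{Fr}).

The reason for it is the following. If the multiplicity is small and $\theta$ is large, then two sheets of a general projection $Y\to{\mathbb C}^n$ are very close to each other along $v$. Between them lies a branch of the polar hypersurface, and near that branch all partial derivatives of the equation vanish to high order.\vspace{0.1cm}

{\bf Proposition 7.} {\it Let $Y=\{f=0\}\subset{\mathbb C}^{n+1}$, $n\geqslant 2$, be an irreducible normal hypersurface with an isolated singular point $o$ of multiplicity $m$ and Milnor number $\mu$. For every divisorial valuation $v$ with centre $o$ there is a number
$$
L\geqslant\max\Bigl\{\lambda_n,\ \frac{\theta}{m-1}\Bigr\}
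$$
such that}
$$
(\Lambda_{n-1}-A+L)^{n+1}\leqslant\mu\,L^2\lambda_1\cdots\lambda_{n-1}.
$$

{\bf Proof.} Choose general linear coordinates $z_1,\dots,z_n,y$. Then $v(f_y)=\theta$, and $f(0,y)$ vanishes to order exactly $m$ at $y=0$. Let $\partial_j=\partial/\partial z_j$ be the derivations of $K$ dual to $dz_1,\dots,dz_n$. These forms are a basis of $\Omega_0$, which contains both $t^{\lambda_n}\Omega$ and $dy$. Hence
\begin{equation}\label{partial}
v(\partial_j)\geqslant-\lambda_n,\qquad v(\partial_jy)\geqslant 0.
\end{equation}

Let $T$ be a new variable. Identify the polynomial ring of ${\mathbb C}^{n+1}$ with the subring ${\mathbb C}[z,T]$ of $K[T]$, and expand $f$ around its root $y\in K$:
$$
P(T)=f(z,T)=\sum_{i\geqslant 1}c_i(T-y)^i,\qquad c_i\in{\cal O}_{Y,o}.
$$
Here $v(c_1)=\theta$ and $v(c_m)=0$. Set
$$
\kappa=\max_{i\geqslant 2}\frac{\theta-v(c_i)}{i-1}\geqslant\frac{\theta}{m-1},\qquad L=\max\{\kappa,\lambda_n\},\qquad J=\theta+L-\lambda_n.
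$$
By (\ref{mather}), $J=\Lambda_{n-1}-A+L$. By the definition of $\kappa$,
\begin{equation}\label{coeff}
v(c_i)+(i-1)L\geqslant\theta\qquad\mbox{for all } i\geqslant 1.
\end{equation}

{\it Step 1: a valuation on the ambient space.} Extend $v$ to the algebraic closure $\overline K$. For $\xi\in\overline K$ and $\rho>0$, the formula
$$
w_{\xi,\rho}\Bigl(\sum g_i(T-\xi)^i\Bigr)=\min_i\,\bigl(v(g_i)+i\rho\bigr)
$$
defines a valuation on $\overline K[T]$. It is non-decreasing in $\rho$, and $w_{\xi,\rho}=w_{\xi',\rho}$ when $v(\xi-\xi')\geqslant\rho$.

If $L=\lambda_n$, put $\xi=y$. If $L=\kappa>\lambda_n$, consider the derivative
$$
P'=\sum_{i\geqslant 1}ic_i(T-y)^{i-1}.
$$
In this case (\ref{coeff}) is an equality for $i=1$ and for some $i\geqslant 2$. So the Newton polygon of $P'$ has a side of slope $-L$, and we let $\xi$ be a root of $P'$ with $v(\xi-y)=L$. In both cases set
$$
w_0=w_{y,L}=w_{\xi,L},\qquad w=w_{\xi,\,2L-\lambda_n}\geqslant w_0.
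$$
Since $w(z_j)>0$ and $w(T)>0$, the valuation $w$ is centred at the origin of ${\mathbb C}^{n+1}$.\vspace{0.1cm}

{\it Step 2: all partial derivatives of $f$ have $w$-value at least $J$.} By (\ref{coeff}), $w_0(P')\geqslant\theta$. If $L=\lambda_n$, this says that $w(P')\geqslant J$. Otherwise $P'=(T-\xi)Q$ with $w_0(Q)\geqslant\theta-L$, and again
$$
w(P')\geqslant(2L-\lambda_n)+(\theta-L)=J.
$$
Applying $\partial_j$ to the coefficients of $P$, we get
$$
f_{z_j}(z,T)=\sum_{i\geqslant 1}(\partial_jc_i)(T-y)^i-(\partial_jy)P'.
$$
By (\ref{der}), (\ref{partial}) and (\ref{coeff}), the $i$-th term of the sum has $w_0$-value at least $v(c_i)-\lambda_n+iL\geqslant J$. The last term has $w$-value at least $J$ by (\ref{partial}). Thus $w(f_{z_j})\geqslant J$.\vspace{0.1cm}

{\it Step 3: counting monomials.} Let $g\in{\mathbb C}[z,T]$ have degree $i$ in $T$, and let $z^\alpha$ be the highest monomial of its leading coefficient $g_i(z)$. The coefficient of $(T-\xi)^i$ in $g$ is also $g_i(z)$. By Proposition 1,
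$$
w(g)\leqslant\alpha\cdot\lambda+i(2L-\lambda_n).
$$
Let $\mathfrak j$ be the ideal generated by the partial derivatives of $f$ in the local ring of ${\mathbb C}^{n+1}$ at $o$. By Step 2, the monomials $z^\alpha T^i$ with $\alpha\cdot\lambda+i(2L-\lambda_n)<pJ$ are linearly independent modulo $\mathfrak j^p$. The colength of $\mathfrak j^p$ is $\mu\binom{p+n}{n+1}$. Letting $p\to\infty$, we obtain
$$
J^{n+1}\leqslant\mu\,(2L-\lambda_n)\,\lambda_1\cdots\lambda_n.
$$
Finally, $(2L-\lambda_n)\lambda_n\leqslant L^2$. Q.E.D.\vspace{0.3cm}


{\bf 6. Comparison of the estimates.} We now finish the proof of Proposition 3. For a valuation $v$ write
$$
a=\frac{A}{\lam},\qquad \Pi=\prod_{j=1}^{n-1}\frac{\lambda_j}{\lam}.
$$
By the inequality of arithmetic and geometric means, $\Pi\leqslant 1$.

If $Y$ were non-singular at $o$, then (\ref{mather}) would give $A=\Lambda_n\geqslant n\lam$ for every valuation, contradicting Proposition 5 with $s=0$. So $o$ is a singular point of $Y$, and hence of $X$.

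When $r=1$, the multiplicity of $Y$ at $o$ is $m=\mult_oX\geqslant 2$, and Bezout's theorem gives $\mu\leqslant M^{n+1}$. Apply Proposition 7 with $b=L/\lam$, and note that $\theta=\Lambda_n-A\geqslant(n-a)\lam$. We get
\begin{equation}\label{hyp}
(n-1-a+b)^{n+1}\leqslant M^{n+1}b^2\,\Pi,\qquad (m-1)b\geqslant n-a.
\end{equation}
For any $r$, Proposition 6 with $b=\lambda_n/\lam$ reads
\begin{equation}\label{ci}
(n-1-a+b)^n\leqslant\deg X\cdot M^n\,b\,\Pi.
\end{equation}

{\it Case 1: $r=1$ and $o$ satisfies} (a). Here $n=N-k$ and $N\geqslant 5km$. Proposition 5 with $s=0$ gives a valuation with $a<2k$. By the second inequality in (\ref{hyp}),
$$
b>\frac{N-3k}{m-1}\geqslant 5kq,\qquad\mbox{where}\quad q=\frac{N-3k}{N-5k}>1.
$$
By the first,
$$
b^{-2}(N-3k-1+b)^{n+1}<(N-1)^{n+1}.
$$
The left-hand side increases with $b$ for $b\geqslant 2$, so this remains true with $5kq$ in place of $b$. Since
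$$
N-3k-1+5kq=qN-1\geqslant q(N-1),
$$
we conclude that $q^{n-1}<25k^2$. On the other hand,
$$
(n-1)\log q\geqslant(N-k-1)\Bigl(1-\frac1q\Bigr)=(N-k-1)\,\frac{2k}{N-3k}\geqslant 2k.
$$
Hence $e^k<5k$, which is false for $k\geqslant 3$.\vspace{0.1cm}

{\it Case 2: $o$ satisfies} (b) {\it or the hypothesis of Theorem 2.} Put $\ell=0$ in the first situation and $\ell=\lceil\log\deg X\rceil$ in the second. In both,
$$
M\geqslant c(o)\geqslant 25k+4\ell,\qquad n-1=M-k\geqslant 24k+4\ell.
$$
Take the valuation of Proposition 5 with $s=4k+2\ell$. By (Y3),
$$
(24k+4\ell)\lambda_1\leqslant A<2k\lam+(8k+4\ell)\lambda_1.
$$
It follows that
$$
\frac{\lambda_1}{\lam}<\frac18,\qquad 0<a<3k+\frac{\ell}{2}\leqslant\frac{n-1}{8}.
$$

The numbers $x_j=\lambda_j/\lam$, $j\leqslant n-1$, have mean 1, so $\Pi=\prod x_je^{1-x_j}$. The function $xe^{1-x}$ is at most 1 and increases on $(0,1)$, and $x_1=\dots=x_{s+1}<\frac18$. Since $\log 8-\frac78>\frac65$, we get
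\begin{equation}\label{pi}
\log\Pi<-\frac65\,(4k+2\ell).
\end{equation}

To bound $\Pi$ from below, put $u=1-a/(n-1)$. Then $\frac78<u<1$, so $u^{n-1}\geqslant e^{-8a/7}$. Recall that $M=n+k-1$. In the situation of (b), the inequality of arithmetic and geometric means gives
$$
(n-1-a+b)^{n+1}\geqslant(n+1)^{n+1}u^{n-1}\,\frac{b^2}{4},
$$
and so by (\ref{hyp})
$$
\Pi\geqslant\frac14\Bigl(\frac{n+1}{M}\Bigr)^{n+1}u^{n-1}\geqslant\frac14\,e^{2-k-8a/7}.
$$
In the situation of Theorem 2 it gives $(n-1-a+b)^n\geqslant n^nu^{n-1}b$, and so by (\ref{ci})
$$
\Pi\geqslant\frac{1}{\deg X}\Bigl(\frac nM\Bigr)^nu^{n-1}\geqslant e^{1-k-\ell-8a/7}.
$$
In both situations
$$
\log\Pi>-k-\ell-\frac{8a}{7}>-\frac{31k+11\ell}{7}.
$$
This contradicts (\ref{pi}), because $\frac{31}{7}<\frac{24}{5}$ and $\frac{11}{7}<\frac{12}{5}$.

This proves Proposition 3, and with it Theorems 1 and 2.\vspace{0.1cm}

{\bf Remark 2.} (i) For isolated singularities, $N/15$ cannot be replaced by $N/2$. For even $N\geqslant 4$, the hypersurface
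$$
(x_0x_1-x_N^2)^{N/2}+x_1^N+\dots+x_{N-1}^N=0
$$
has a single singular point, of multiplicity $N/2$. It is preserved by the additive group with generator $x_1\partial/\partial x_N+2x_N\partial/\partial x_0$, and is therefore ruled. By contrast, for large $N$, ordinary points of multiplicity up to $N-3$ do not affect superrigidity \cite{Z2}.\vspace{0.1cm}

(ii) The dependence of (a) on $\sigma$ is of the right order. Let $N=p(\sigma+2)$ with $p\geqslant 2$, and consider the hypersurface
$$
x_1^p\,(u_0^{N-p}+\dots+u_\sigma^{N-p})+x_1^N+\dots+x_{N-\sigma}^N=0.
$$
Its singular locus is the $\sigma$-plane $\{x=0\}$, and its multiplicities are at most $p+1=N/(\sigma+2)+1$. The blow up of this plane with weights $(\sigma+2,1,\dots,1)$ has discrepancy zero, so the hypersurface is not even terminal.\vspace{0.1cm}

(iii) A lower bound for $c(o)$ is necessary. The Noether--Fano criterion, applied to the hyperplanes through $o$, shows that $c(o)>1$ at every point of a superrigid $X$. An ordinary point of multiplicity $N-2$ has $c(o)=2$, and the projection from it defines a non-biregular birational involution. So for isolated singularities the best constant in (b) lies between 2 and 75, whatever $N$ is. We do not know the best constants in (a) and (b), or whether Theorem 1(a) has an analogue for $r\geqslant 2$.

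\end{document}
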